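\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\cG}{\mathcal G}
\newcommand{\uG}{\underline G}
\newcommand{\ucG}{\underline{\mathcal G}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\bM}{\mathbf M}
\newcommand{\Mloc}{M^{\mathrm{loc}}}
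\newcommand{\Mss}{M^{\mathrm{ss}}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\val}{val}

\begin{document}
\title{Semistable resolutions of local models of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We resolve the singularities of affine Schubert varieties, and of their degenerations in mixed characteristic, by weighted blow-ups along orbit closures. As an application, every local model of an essentially tame group admits an equivariant semistable resolution after a finite extension of the base. This includes all local models when $p\geq5$. For tame groups we obtain regular log smooth resolutions without extending the base. Consequently, every Shimura variety of abelian type with parahoric or pro-$p$ Iwahori level at an odd prime has a semistable model over a finite extension. The construction uses loop rotation and destackification, and it requires no equations.
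\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $G$ be an adjoint semisimple group over a finite extension $F$ of $\Q_p$. Let $\mu$ be a conjugacy class of minuscule cocharacters, with field of definition $E$ and flag variety $X_\mu$. A point $\xi$ of the Bruhat-Tits building has a smooth stabilizer group scheme $\cG_\xi$, whose neutral component $\cG_\xi^\circ$ is parahoric. The \emph{local model} $\Mloc$ is a flat projective model of $X_\mu$ over $O_E$ with an action of $\cG_\xi$. Its geometric special fiber is a union of affine Schubert varieties, and it describes the singularities of integral models of Shimura varieties with parahoric level \cite{PZ,KPZ}.

We call $G$ \emph{tame} if it splits over a tamely ramified extension, and \emph{essentially tame} if it is a product of Weil restrictions of tame groups. Every $G$ is essentially tame when $p\geq5$. So is the adjoint group of every Shimura datum of abelian type when $p\geq3$.

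Local models are rarely semistable; see the classification of He, Pappas and Rapoport \cite{HPR}. It is a long-standing problem to make them semistable, or at least toroidal or regular, by an equivariant modification that does not change the generic fiber (cf.\,\cite{PRS,Pa}). Equivariance is what allows the modification to be transported to Shimura varieties. Genestier \cite{Ge} treated Siegel modular varieties of genus $3$ with Iwahori level. Faltings \cite{Fa1,Fa2} treated certain lattice chains of length two and matrix singularities of small rank, and G\"ortz \cite{Go} treated $\mathrm{GL}_4$ and $\mathrm{GL}_5$. There are also constructions for particular unitary and orthogonal groups, for example \cite{Kr,PZa}. To our knowledge the problem has remained open even for Siegel modular varieties of arbitrary genus with Iwahori level. Alterations \cite{dJ} change the generic fiber, and spreading out a resolution from characteristic zero reaches only sufficiently large $p$ for each fixed type.

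The constructions just listed work with explicit equations. Besson, Hong and Yu \cite{BHY1,BHY2} showed that the expected equations of a spherical Schubert variety $\Gr_{\preceq\lambda}$ can define a nonreduced scheme in every type other than $A$ and $C$. This happens even for sums of minuscule coweights, the case that arises from Weil restrictions. Their calculations take place in the tangent space
\[
T_{e_\nu}\Gr_G=\Ad_{u^\nu}\bigl(u^{-1}\g[u^{-1}]\bigr)
\]
at a torus-fixed point, where $u$ is the loop variable. In this paper we use a single feature of that space: a twisted loop rotation has positive weights on it, and nonpositive weights on the stabilizer of $e_\nu$. This turns out to be enough to resolve the singularities without knowing their equations.

A scheme over $O_L$ is \emph{strictly semistable} if it is regular and flat, and its special fiber is a reduced divisor with simple normal crossings. Our main result is the following.

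\begin{introtheorem}[Theorem \ref{thm:main}]\label{intro:main}
Let $G$ be essentially tame, and let $\mu$ and $\xi$ be arbitrary. There are a finite extension $L/E$, a strictly semistable $O_L$-scheme $\Mss$ with an action of $\cG_\xi$, and an equivariant projective morphism
\[
\Mss\longrightarrow\Mloc\otimes_{O_E}O_L
\]
which is an isomorphism on generic fibers.
\end{introtheorem}

For tame groups no extension is needed if multiplicities are allowed.

\begin{introtheorem}[Theorem \ref{thm:tame}]\label{intro:tame}
Let $G$ be tame. There is a $\cG_\xi$-equivariant projective morphism $\widetilde M\to\Mloc$, an isomorphism on generic fibers, such that $\widetilde M$ is regular and log smooth over $O_E$ and its reduced special fiber has simple normal crossings.
\end{introtheorem}

There is no restriction on $p$ in these two theorems. If tame stacks are allowed, the extension in Theorem \ref{intro:main} can be made explicit. For a split simple group with Iwahori level it suffices to adjoin an $h$-th root of a uniformizer, where $h$ is the Coxeter number.

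Together with the local model diagram of Kisin, Pappas and Zhou \cite{KPZ}, these results give the following.

\begin{introtheorem}[Theorem \ref{thm:shimura}]
Let $p>2$. A Shimura variety of abelian type, with parahoric level at $p$ and sufficiently small level away from $p$, has a strictly semistable model over a finite extension of each $p$-adic completion of its reflex field. This model is projective over the integral model of \cite{KPZ}. The same holds for pro-$p$ Iwahori level.
\end{introtheorem}

We do not determine the smallest possible extension, and we do not treat the boundary of a noncompact Shimura variety.

The method also applies to Schubert varieties over a field. Bott-Samelson resolutions usually modify the smooth locus, and in positive characteristic there is no general theorem to replace them.

\begin{introtheorem}[Theorem \ref{thm:schubert}]
Over any field, every affine Schubert variety of a split semisimple group has an equivariant projective resolution that is an isomorphism over the smooth locus, and in which the preimage of the singular locus is a divisor with simple normal crossings.
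\end{introtheorem}

Here is the idea of the proof. A transversal slice to an orbit is a cone, whose coordinates have various positive weights. The blow-up of its vertex with these weights, taken as a stack, is a line bundle over the quotient of the punctured cone by $\Gm$. It therefore removes the worst singularity and creates no new one. The difficulty is that the weights depend on a choice of point and slice, whereas an equivariant construction needs a center that is stable under the whole group. Proposition \ref{prop:center} shows that the weighted center is stable, precisely because the stabilizer has weights of the opposite sign. We can then blow up the orbit closures in order of dimension, and return from stacks to schemes by Bergh's theorem \cite{Be}.

A local model has no loop rotation. We therefore work with a family over $O_F[t]$ that has one, and set $t$ equal to a uniformizer only at the end. Loop rotation survives the resolution and forces it to be log smooth over the $t$-line, even when multiplicities are divisible by $p$. Weil restrictions are handled by twisted products, as in the splitting models of Pappas and Rapoport \cite{PR1}. The last step is the combinatorial semistable reduction theorem of \cite{KKMS}.

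Several of these ideas have precedents. Genestier \cite{Ge} blows up Schubert varieties successively, and MacPherson and Procesi \cite{MP} do so for conical stratifications, both without weights. Contracting slices go back to \cite{KL}; see also \cite{Br}. Stack-theoretic weighted blow-ups are developed in \cite{ATW,QR,Wl}. Our sign condition is the one satisfied by unstable strata in geometric invariant theory (cf.\,\cite{HL}), and our centers are analogous to the weighted normal structures on filtered manifolds in \cite{HH}. Loop rotation on global Schubert varieties was used in \cite{Zh}.

\section{Conical orbits and weighted blow-ups}\label{sec:general}

This section contains the general resolution theorem. We attach an invariant weighted center to each orbit satisfying a condition on weights, compute its blow-up, and iterate.

\subsection{Cones and slices}\label{subsec:cones}
Let $O$ be a field or a discrete valuation ring, with residue field $k$. Let $B$ be $\Spec O[t]$ or $\Spec O$. In the second case, references to $t$ are to be ignored. We fix
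\begin{itemize}
\item a smooth affine $B$-group scheme $H$ with connected fibers;
\item a projective $B$-scheme $X$ with an action of $H$;
\item a split $O$-torus $\T$, which scales $t$ and acts on $H$ and $X$ compatibly with the maps to $B$, the group law and the action of $H$.
\end{itemize}
We assume that $X$ has a $\T$-equivariant ample line bundle. We write $\bar H$ for the fiber of $H$ over $t=0$. The words \emph{invariant} and \emph{equivariant} refer to both $H$ and $\T$.

Given a cocharacter $\chi$ of $\T$, a function $f$ has \emph{degree} $n$ if $f(\chi(a)y)=a^nf(y)$. A tangent vector has \emph{weight} $n$ if $\chi(a)$ multiplies it by $a^n$. A \emph{cone} is the spectrum of a finitely generated algebra $A=\bigoplus_{n\geq0}A_n$ with $A_0=O$. Its \emph{vertex} is the $O$-point defined by $A_{>0}$. If a closed $\Gm$-stable subset of a cone meets a fiber over $\Spec O$, then it contains the vertex of that fiber.

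Let $\Spec A$ be any affine $O$-scheme of finite type with a $\Gm$-action, and let $x$ be a fixed $O$-point with ideal $I$. Let $J$ be the ideal generated by the homogeneous elements of $I$ of degree $\leq0$. The \emph{attractor} $\Spec A/J$ is a cone. Every equivariant morphism from a cone that sends the vertex to $x$ factors through it.

\begin{lemma}\label{lem:attractor}
\begin{enumerate}
\item If all weights on the tangent space of $\Spec A_k$ at $x_k$ are positive, the attractor is open in $\Spec A$.
\item Suppose $A$ is smooth over $O$, and choose homogeneous lifts of a basis of $I/I^2$. Then $A/J$ is the polynomial ring on the lifts of positive degree.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Nakayama's lemma $I/I^2$ has positive degrees, hence so does each $I^n/I^{n+1}$ with $n\geq1$. Thus $J\subset\bigcap_nI^n$, and $J$ vanishes near $x$ by Krull's theorem. The support of $J$ is closed, is $\Gm$-stable and misses $x$, so it misses the attractor. The attractor is therefore the complement of this support.

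(2) Write $g$ for the lifts of positive degree and $g'$ for the others. Then $A/I^n=O[g,g']/(g,g')^n$, and $J$ has image $(g')$ in this ring. Since the image of $I^n$ in $A/J$ lies in degrees $\geq n$, we get $A/J=O[g]$.
\end{proof}

\begin{definition}\label{def:conical}
Let $x\in X(O)$ be a $\T$-fixed point over $t=0$, and let $\chi$ be a cocharacter of $\T$ for which $t$ has positive degree. The pair $(x,\chi)$ is \emph{conical} if
\begin{enumerate}
\item all weights of $\chi$ on $T_{x_k}X_k$ are positive;
\item all weights of $\chi$ on the Lie algebra of the stabilizer of $x_k$ in $\bar H_k$ are nonpositive.
\end{enumerate}
The image $C$ of $\bar H\to X$, $h\mapsto hx$, is then called a \emph{conical orbit}.
\end{definition}

Fix a conical pair. The nonvanishing locus of a suitable $\T$-eigensection of a power of the ample bundle is a $\T$-stable affine neighborhood of $x$. By Lemma \ref{lem:attractor}(1), the attractor $V=\Spec A$ of $x$ is a $\T$-stable open cone in $X$.

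Choose homogeneous functions $g_1,\dots,g_d,g'_1,\dots,g'_{d'}$ on $H$ which vanish on the unit section and give a basis of its conormal bundle, with
\[
\deg g_i>0,\qquad \deg g'_i\leq0.
\]
Let $U\subset H$ be the attractor of the unit of $\bar H$. Lemma \ref{lem:attractor}(2) gives $U=\Spec\cO(B)[g]$. The universal property of attractors shows that $U$ is a subgroup scheme over $B$ and that it preserves $V$. Let $\bar U$ be its fiber over $t=0$.

\begin{lemma}\label{lem:slice}
There is a closed subcone $\Sigma=\Spec R$ of $V$ such that the action map $U\times_B\Sigma\to V$ is an isomorphism. The action map $H\times_B\Sigma\to X$ is smooth.
\end{lemma}

\begin{proof}
The orbit map $\bar U\to V$ is a morphism of cones. By Definition \ref{def:conical}(2) it is injective on tangent spaces at the closed point of the vertex. Hence $A\to O[g]$ is surjective. Choose homogeneous preimages $f_i\in A$ of the $g_i$, and let $\Sigma$ be their common zero scheme. The morphism
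\[
U\times_BV\longrightarrow\A^d\times V,\qquad (h,y)\longmapsto\bigl(f_1(hy),\dots,f_d(hy),y\bigr)
\]
corresponds to a map of graded free $A$-modules which is an isomorphism modulo $A_{>0}$. So it is an isomorphism. Therefore $\{(h,y):hy\in\Sigma\}$ projects isomorphically to $V$. Its identification with $U\times_B\Sigma$ by $(h,y)\mapsto(h^{-1},hy)$ proves the first claim.

The action map $H\times_BV\to X$ is smooth. It is the composite of the smooth surjection $H\times_BU\times_B\Sigma\to H\times_B\Sigma$ with $H\times_B\Sigma\to X$. This proves the second claim.
\end{proof}

\subsection{The invariant weighted center}
Let $X'\subset X$ be an invariant open subscheme containing $C$ as a closed subset. Then $V\subset X'$. For $n\geq1$ put
\[
V_n=\Spec A/A_{\geq n},\qquad \Sigma_n=\Spec R/R_{\geq n}.
\]
Let $Z_n\subset X'$ be the schematic image of the action map $H\times_BV_n\to X'$, and let $\cI_n$ be its ideal. The scheme $Z_n$ has support $C$ and depends only on $(x,\chi)$. It is invariant, because $V_n$ is $\T$-stable and schematic images commute with flat base change. The next proposition is the key step of the paper.

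\begin{proposition}\label{prop:center}
We have $Z_n\cap V=U\times_B\Sigma_n$. In particular, $\cI_n\cO_\Sigma=R_{\geq n}$.
\end{proposition}

\begin{proof}
The inclusion $\supseteq$ holds since $\Sigma_n\subset V_n$. For the converse, take $f\in R_m$ with $m\geq n$, and regard it as a $U$-invariant function on $V=U\times_B\Sigma$. Put $\Phi(h,y)=f(hy)$. This function has degree $m$ on the open subset $\Omega\subset H\times_BV$ where $hy\in V$. We must show that it vanishes on $\Omega\cap(H\times_BV_n)$.

Let $P\subset H$ be the subscheme $g_1=\dots=g_d=0$, and let a hat denote completion along the unit section. The $g'_i$ are coordinates on $\widehat P$. Multiplication $\widehat U\times_B\widehat P\to\widehat H$ is an isomorphism, as one sees on conormal bundles. Expand
\[
\Phi|_{\widehat P\times_BV}=\sum_\alpha\Phi_\alpha\,g'^{\,\alpha},\qquad\Phi_\alpha\in A.
\]
Then $\deg\Phi_\alpha=m-\deg g'^{\,\alpha}\geq n$. Hence $\Phi$ vanishes on $\widehat P\times_BV_n$. Since $\Phi$ is invariant under left multiplication by $U$, it vanishes on $\widehat H\times_BV_n$.

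By Krull's theorem, $\Phi$ vanishes on an open neighborhood of the unit section in $H\times_BV_n$. The morphism $H\times_BV_n\to V_n$ is smooth with geometrically integral fibers, and this neighborhood meets every fiber. It is therefore schematically dense, and the claim follows.
\end{proof}

We recall weighted blow-ups, following \cite{QR,Wl}. Let $\cI_n$, $n\in\Z$, be a decreasing sequence of ideals on a noetherian algebraic stack, with $\cI_n=\cO$ for $n\leq0$. Suppose that $\mathcal R=\bigoplus_{n\in\Z}\cI_nz^{-n}$ is a finitely generated algebra. Let $\mathcal R_+$ be the ideal generated by its terms with $n>0$. The \emph{weighted blow-up} is
\[
\Bl=\bigl[(\Spec\mathcal R\setminus V(\mathcal R_+))/\Gm\bigr],
\]
the stack-theoretic $\Proj$ of $\bigoplus_{n\geq0}\cI_n$. It is proper with finite diagonal, it is an isomorphism outside $V(\cI_1)$, and it commutes with flat base change. Its exceptional divisor is $z=0$. Ordinary blow-ups and root stacks are special cases.

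\begin{proposition}\label{prop:step}
The ideals $\cI_n$ define an equivariant weighted blow-up $\Bl X'\to X'$. There is a scheme $Y$ with morphisms
\[
\Bl X'\xleftarrow{\ a\ }Y\xrightarrow{\ (b,z)\ }(X'\setminus C)\times\A^1
\]
having the following properties.
\begin{enumerate}
\item The map $a$ is smooth and surjective, $(b,z)$ is smooth, and the exceptional divisor pulls back to $z=0$.
\item For each invariant closed subscheme $Z\subset X'\setminus C$, the schemes $a^{-1}Z$ and $b^{-1}Z$ agree where $z\neq0$.
\item Up to a unit, $a^*t=z^{\deg t}\,b^*t$.
\end{enumerate}
\end{proposition}

\begin{proof}
The smooth map $H\times_B\Sigma\to X'$ covers a neighborhood of $C$. By invariance and Proposition \ref{prop:center}, it pulls $\cI_n$ back to the ideal generated by $R_{\geq n}$. Hence $\mathcal R$ is a finitely generated algebra, and the pullback of $\Bl X'$ is $H\times_B\Bl\Sigma$.

The algebra $\bigoplus_nR_{\geq n}z^{-n}$ is the polynomial ring in $z$ over its subring $\bigoplus_mR_mz^{-m}\simeq R$. So, with $\Sigma^*=\Sigma\setminus x$,
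\[
\Bl\Sigma=[(\Sigma^*\times\A^1)/\Gm],
\]
and the map to $\Sigma$ is $(y,z)\mapsto\chi(z)y$. Note that $\Sigma^*$ misses $C$, by Proposition \ref{prop:center} with $n=1$.

Let $Y_C$ be the scheme of tuples $(h,h',y,z)$, where $(y,z)\in\Sigma^*\times\A^1$, and where $h,h'\in H$ lie over the images in $B$ of $\chi(z)y$ and of $y$, respectively. Let $a$ be the composite of smooth maps
\[
Y_C\longrightarrow H\times_B\Bl\Sigma\longrightarrow\Bl X'
\]
that forgets $h'$, and put $b=h'y$. The map $(b,z)$ is smooth by Lemma \ref{lem:slice}. Where $z\neq0$ we have $a=h\chi(z)y$, which gives (2) and (3). The image of $a$ contains the exceptional divisor. To obtain $Y$, take the disjoint union of $Y_C$ with $(X'\setminus C)\times\Gm$, on which $a$ and $b$ are the first projection.
\end{proof}

The same proposition holds for a finite disjoint union of closed conical orbits, with the union of the corresponding schemes $Z_n$ as center.

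\subsection{The resolution theorem}
Suppose now that
\begin{equation}\label{eq:chain}
X=X_0\supset X_1\supset\dots\supset X_r=X^\circ
\end{equation}
are invariant open subschemes, and that each $X_{j-1}\setminus X_j$ is a finite disjoint union of conical orbits, each closed in $X_{j-1}$. Choose a conical pair for each orbit. We assume that $t$ has the same degree $c$ for all of them.

\begin{theorem}\label{thm:stack}
There is a sequence of $r$ equivariant weighted blow-ups $\cX\to X$, which is an isomorphism over $X^\circ$, with the following property. The complement of $X^\circ$ in $\cX$ is the union of invariant Cartier divisors $D_1,\dots,D_r$, and there is a scheme $Y$ with morphisms
\[
\cX\xleftarrow{\ a\ }Y\xrightarrow{\ (b,z)\ }X^\circ\times\A^r
\]
such that:
\begin{enumerate}
\item $a$ is smooth and surjective, $(b,z)$ is smooth, and $a^{-1}D_j=\{z_j=0\}$;
\item for each invariant closed subscheme $Z\subset X^\circ$, the schemes $a^{-1}Z$ and $b^{-1}Z$ agree where $z_1\cdots z_r\neq0$;
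\item up to a unit, $a^*t=(z_1\cdots z_r)^c\,b^*t$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $r=0$ take $\cX=Y=X$. Suppose that $\cX'$, $Y'$, $a'$, $b'$ have been constructed for $X_{r-1}$. Let $Z_n\subset X_{r-1}$ be the centers attached to the orbits in $X_{r-1}\setminus X_r$, and let $\overline Z_n$ be their schematic closures in $\cX'$. These are invariant. We claim that
\begin{equation}\label{eq:closure}
a'^{-1}\overline Z_n=b'^{-1}Z_n .
\end{equation}
The two sides agree where $z_1\cdots z_{r-1}\neq0$, by (2). This open part is schematically dense in the left side because $a'$ is flat. It is schematically dense in the right side because that scheme is flat over $Z_n\times\A^{r-1}$. This proves \eqref{eq:closure}.

Hence the $\overline Z_n$ define an equivariant weighted blow-up $\cX\to\cX'$, and
\[
\cX\times_{\cX'}Y'=Y'\times_{b',X_{r-1}}\Bl X_{r-1}.
\]
Let $D_r$ be its exceptional divisor, and pull back the earlier divisors to $\cX$. Let $Y''$ be the scheme given by Proposition \ref{prop:step} for $X_{r-1}$, and put $Y=Y'\times_{b',X_{r-1}}Y''$. This is a smooth cover of $\cX$. It is smooth over $\A^{r-1}\times Y''$, hence over $\A^{r-1}\times X_r\times\A^1$. Properties (1) and (3) follow. For (2), apply the inductive hypothesis to the schematic closure of $Z$ in $X_{r-1}$, and then Proposition \ref{prop:step}(2) to $Z$.
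\end{proof}

To return to schemes we use the following result of Bergh \cite[Theorem 1.2]{Be}. Let $\cX$ be a smooth tame stack of finite presentation over a noetherian scheme, with diagonalizable stabilizers. Let $(D_j)$ be an ordered set of smooth divisors with relative simple normal crossings. Then there is a sequence of blow-ups in smooth centers and of root constructions along smooth divisors with the following effect. The coarse space of the final stack is smooth over the base, and the transforms of the $D_j$ together with the exceptional divisors give an ordered set of smooth divisors on it with relative simple normal crossings. The sequence is functorial for base change and for smooth stabilizer-preserving morphisms.

\begin{theorem}\label{thm:scheme}
In the situation of \eqref{eq:chain}, suppose that $X^\circ$ is smooth over $O$.
\begin{enumerate}
\item There is an equivariant projective morphism $\widetilde X\to X$, an isomorphism over $X^\circ$, such that $\widetilde X$ is smooth over $O$ and $\widetilde X\setminus X^\circ$ is a union of smooth invariant divisors $\widetilde D_i$ with relative simple normal crossings. It carries an equivariant relatively ample line bundle.
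\item Consider an automorphism of $(X,H,B)$, possibly semilinear over $O$, that preserves each $X_j$ and each center $Z_n\subset X_j$. It lifts to $\widetilde X$ and preserves each $\widetilde D_i$.
\item Suppose that $X^\circ=\{t\neq0\}$, and that for some cocharacter of $\T$ the degree of $t$ is invertible in $O$. Then $(\widetilde X,\bigcup\widetilde D_i)\to(B,\{t=0\})$ is log smooth.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:stack}(1), the stack $\cX$ is smooth over $O$ and the $D_j$ are smooth with relative simple normal crossings. By construction it is a quotient of a scheme by $\Gm^r$ and has finite diagonal. So it is tame with diagonalizable stabilizers. Apply Bergh's theorem, and let $\widetilde X$ be the final coarse space.

Functoriality for the maps $\Spec O\leftarrow X^\circ\to\cX$ shows that nothing is modified over $X^\circ$. The projection and the action $H\times_B\cX\rightrightarrows\cX$ are smooth and stabilizer-preserving, and they pull each $D_j$ back to the same divisor. Hence all centers in Bergh's sequence are $H$-stable, and the action lifts. The same argument applies to $\T$ and to the automorphisms in (2).

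Every step from $X$ onward is the stack-theoretic $\Proj$ of an invariant graded algebra on a tame stack. The coarse space of such a $\Proj$ is the usual $\Proj$ of the direct image of that algebra on the previous coarse space. This gives projectivity and the ample bundle, and completes the proof of (1) and (2).

For (3), the given cocharacter generates a vector field on $\widetilde X$ that is tangent to every $\widetilde D_i$. Its pairing with $dt/t$ is a unit. So $dt/t$ generates a direct summand of $\Omega^1_{\widetilde X/O}(\log\bigcup\widetilde D_i)$. As $\widetilde X$ is log smooth over $O$, it is log smooth over $B$ by \cite[Proposition 3.12]{Ka1}.
\end{proof}

\section{Affine Schubert varieties and their degenerations}

We now show that all orbits in an affine flag variety are conical. They remain conical in the total space of the degeneration from an affine Grassmannian, so Section \ref{sec:general} applies to both spaces.

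\subsection{Loop rotation at torus-fixed points}\label{subsec:loop}
Let $O$ be as before. Let $e\geq1$ be invertible in $O$, and assume that $O$ contains a primitive $e$-th root of unity $\zeta$. Let $\mathsf G$ be a split semisimple $O$-group, with maximal torus $\mathsf T$ and a pinned automorphism $\sigma$ such that $\sigma^e=1$. Put $u=v^e$ and $\sigma(v)=\zeta v$, and define
\[
\uG=\bigl(\Res_{O[v^{\pm1}]/O[u^{\pm1}]}\mathsf G\bigr)^\sigma,\qquad S=(\mathsf T^\sigma)^\circ .
\]
Let $\mathcal N$ be the normalizer of $S$ in $\uG$. We recall some standard facts from \cite{PR2,PZ}.

For every field $\kappa$ over $O$, the apartment of $S$ over $\kappa((u))$ is $X_*(S)_\R$. The Iwahori-Weyl group $\widetilde W$ does not depend on $\kappa$, and its elements have representatives in $\mathcal N(O[u^{\pm1}])$. We have $\Lie\uG=\bigoplus_\psi\g_\psi$, where $\psi=\alpha+n/e$ is an affine function on the apartment and $\g_\psi$ is the space of $\sigma$-invariants in $\Lie(\mathsf G)_\alpha v^n$. Here $\alpha\in X^*(S)$ may be zero. The parahoric subgroup $\cP_y$ at a point $y$ satisfies
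\begin{equation}\label{eq:lie}
\Lie\cP_y=\prod_{\psi(y)\geq0}\g_\psi\otimes\kappa .
\end{equation}

Fix a rational point $\xi$ of the apartment. Let $\Fl_\xi$ be the quotient of the loop group by $\cP_\xi$, and let $x_w\in\Fl_\xi$ be the image of $w\in\widetilde W$. Each geometric orbit of a parahoric $\cP_y$ contains some $x_w$.

The torus $S\times\Gm$ acts on $\uG$ and on $\Fl_\xi$, and it fixes each $x_w$. Here $S$ acts by conjugation, and $a\in\Gm$ acts by the rotation $\rot(a)\colon g(v)\mapsto g(a^{-1}v)$. Note that $\rot(a)$ moves a pole at $v_0$ to $av_0$. Choose a positive multiple $N$ of $e$ with $N\xi\in X_*(S)$. For $y\in\frac1NX_*(S)$ define
\[
\chi_y(a)=\Ad\bigl((Ny)(a)\bigr)^{-1}\circ\rot(a^{N/e}).
\]
This cocharacter has weight $-N\psi(y)$ on $\g_\psi$. It is defined for every $y\in\widetilde W\xi$.

\begin{lemma}\label{lem:weights}
Work over a field $\kappa$.
\begin{enumerate}
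\item The weights of $\chi_{w\xi}$ are positive on $T_{x_w}\Fl_\xi$, and nonpositive on the Lie algebra of the stabilizer of $x_w$ in the loop group.
\item The map $g\cP_\xi\mapsto\Ad_g\Lie\cP_\xi$ to the affine Grassmannian of lattices has finite geometric fibers.
\end{enumerate}
\end{lemma}

\begin{proof}
The stabilizer of $x_w$ is $\cP_{w\xi}$, and the tangent space is the quotient of the loop algebra by $\Lie\cP_{w\xi}$. So (1) follows from \eqref{eq:lie}.

For (2), let $\kappa$ be algebraically closed, and consider the stabilizer of $\Lie\cP_\xi$ in the kernel of the Kottwitz homomorphism. It contains $\cP_\xi$, so it is a parabolic subgroup of the affine Tits system. By \eqref{eq:lie} it contains no simple reflection that moves $\xi$. Hence it equals $\cP_\xi$. The Kottwitz homomorphism has finite image because $\mathsf G$ is semisimple.
\end{proof}

By (2), the Pl\"ucker line bundle pulls back to an equivariant ample line bundle on every stable closed subscheme of finite type in $\Fl_\xi$.

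\begin{theorem}\label{thm:schubert}
Let $O=\kappa$ be a field, and let $X\subset\Fl_\xi$ be the closure of an orbit of $\cP_y$. There is a projective resolution $\widetilde X\to X$, equivariant for $\cP_y$ and for loop rotation, which is an isomorphism over the smooth locus of $X$. The preimage of the singular locus is a divisor with simple normal crossings.
\end{theorem}

\begin{proof}
Take $B=\Spec\kappa$ and $\T=S\times\Gm$. Let $H$ be a jet quotient of $\cP_y$ through which the action on $X$ factors. Every pair $(x_w,\chi_{w\xi})$ with $x_w\in X$ is conical by Lemma \ref{lem:weights}(1). Let $X_j$ be the complement of the orbits of dimension $<j$ that lie in the singular locus, and apply Theorem \ref{thm:scheme}.
\end{proof}

The following example shows why the weights cannot be dropped.

\begin{example}
Take $\kappa=\mathbb C$, type $D_4$, and $\lambda=\omega_1^\vee+\omega_3^\vee+\omega_4^\vee\prec2\theta^\vee$. By \cite[Theorem 3]{BHY2}, the tangent space of $\Gr_{\preceq\lambda}$ at the base point is $\g u^{-1}\oplus\g u^{-2}$. Choose homogeneous generators of the cone $V$ dual to a weight basis of this space, and let $f$ be dual to the highest root vector $x_\theta u^{-2}$.

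The common zeros of the other generators are fixed by the kernel of the weight of $f$, so they have the form $\exp(sx_\theta u^{-2})$. For $s\neq0$ this point lies in $\Gr_{2\theta^\vee}$, which misses $V$. Hence some $f^n$ is a linear combination of other monomials of the same weight, and each of these has more than $n$ factors. Thus the tangent cone is nonreduced, and the argument of Proposition \ref{prop:step} is not available for the ordinary blow-up. The weighted normal cone, by contrast, is $V$ itself.
\end{example}

\subsection{Global Schubert schemes}\label{subsec:global}
Now let $O$ be the ring of integers of a $p$-adic field $F$, with uniformizer $\varpi$, and let $\mathsf G$ be adjoint. Pappas and Zhu \cite[\S4]{PZ} construct a smooth affine $O[u]$-group scheme $\ucG$ with connected fibers. It extends $\uG$, and it gives the parahoric $\cP_\xi$ over $F[[u]]$ and over $k[[u]]$. Its Grassmannian $\Gr_{\ucG}$ classifies a point of the $u$-line together with a $\ucG$-torsor trivialized away from that point. It is ind-projective over $O[u]$ \cite[\S6]{PZ}. Its fiber over $u=0$ is $\Fl_\xi$.

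Since $\ucG$ is smooth and $\{u=\varpi=0\}$ has codimension two,
\begin{equation}\label{eq:hartogs}
\cO(\ucG)=\bigl\{f\in\cO(\uG): f\bigl(\cP_\xi(\bar F[[u]])\bigr)\subset\bar F[[u]]\bigr\}.
\end{equation}
It follows that $S\times\Gm$ acts on $\ucG$. It also follows that an element of $\uG(O[u^{\pm1}])$ lying in $\cP_\xi(F[[u]])$ belongs to $\ucG(O[u])$. In particular $x_w\in\Fl_\xi(O)$ does not depend on the representative of $w$.

By a \emph{symmetry} we mean an automorphism $\phi$ of $\uG$, possibly semilinear over $O$, that fixes $u$, normalizes $S$ and fixes $\xi$. An example is conjugation by an element of $\mathcal N(O[u^{\pm1}])$ fixing $\xi$. Symmetries act on $\ucG$ by \eqref{eq:hartogs}. Over $O[v^{\pm1}]$, a symmetry is a constant semilinear automorphism of $(\mathsf G,\mathsf T)$ composed with some $\Ad(v^\lambda)$. The identity
\[
\Ad(v^\lambda)\rot(a)\Ad(v^{-\lambda})=\Ad(\lambda(a))\rot(a)
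\]
shows that $\phi$ carries $\chi_y$ to $\chi_{\phi(y)}$. Therefore symmetries permute the pairs $(x_w,\chi_{w\xi})$.

Let $\mu$ be a dominant minuscule coweight of $\mathsf G$, and let $e'$ be the size of its $\sigma$-orbit. Choose $m$ with $e'\mid m\mid N$, and put
\[
B=\Spec O[t],\qquad u=t^m .
\]
Over $t\neq0$, adjoining $v$ is an \'etale base change after which $\Gr_{\ucG}$ becomes the affine Grassmannian of $\mathsf G$. Since $e'\mid m$, the closed orbit $\mathsf G/P_\mu$ descends to a scheme $\bM^\circ$ that is smooth and projective over $O[t^{\pm1}]$. Let $\bM$ be its schematic closure in $\Gr_{\ucG}\times_{O[u]}B$. It is flat over $O$ and projective over $B$.

Let $H$ be the $B$-group of $n$-jets of $\ucG$ at $u=t^m$, where $n$ is large enough that the action of the positive loop group on $\bM$ factors through $H$. Put $l=\operatorname{lcm}(e,m)$, and let $\T=S\times\Gm$, where $\Gm$ now scales $u^{1/l}$. The cocharacters $\chi_y$ lift to $\T$, and $t$ has degree $N/m$ for each of them. For the rotation subgroup itself $t$ has degree $l/m$, which divides $e$.

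\begin{theorem}\label{thm:global}
\begin{enumerate}
\item There is an equivariant projective morphism $\widetilde\bM\to\bM$, an isomorphism over $t\neq0$, such that $\widetilde\bM$ is smooth over $O$ and log smooth over $B$. The locus $t=0$ is a union of smooth invariant divisors $\widetilde D_i$ with relative simple normal crossings, and $\widetilde\bM$ has an equivariant ample line bundle.
\item Take a symmetry together with a compatible automorphism of $B$, and suppose that they preserve $\bM^\circ$. Then they act on $\widetilde\bM$ and preserve each $\widetilde D_i$.
\item If $m=N$, there is a sequence of equivariant weighted blow-ups $\mathcal M\to\bM$, an isomorphism over $t\neq0$, such that $\mathcal M$ is smooth over $O$ and $t=0$ is a reduced divisor with relative simple normal crossings.
\end{enumerate}
\end{theorem}

\begin{proof}
We check the hypotheses of Section \ref{sec:general}. The adjoint representation on $\Lie\ucG$ maps $\Gr_{\ucG}$ equivariantly to a Grassmannian of lattices. By Lemma \ref{lem:weights}(2), applied in every fiber, this map is finite on closed subschemes of finite type. So each stable such subscheme has an equivariant ample line bundle.

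The tangent space of $(\Gr_{\ucG}\times_{O[u]}B)_k$ at $x_w$ is an extension of a subspace of $T_0B_k$ by $T_{x_w}\Fl_{\xi,k}$. Its weights for $\chi_{w\xi}$ are positive by Lemma \ref{lem:weights}(1). By the same lemma, $(x_w,\chi_{w\xi})$ is conical whenever $x_w\in\bM(O)$. Let $C_w$ be its orbit.

We claim that if a closed $\T$-stable subscheme $Z\subset\bM$ is flat over $O$ and contains $x_{w,k}$, then it contains $x_w$. Indeed, by Lemma \ref{lem:attractor}(1), the point $x_w$ has an open cone neighborhood $V$ in $Z\cup x_w$. The closed stable subscheme $Z\cap V$ of $V$ is nonempty and flat over $O$. So it meets $V_F$, and therefore contains the vertex of $V_F$. This proves the claim.

Applied to $Z=\bM$, the claim shows that $\bM\setminus\bM^\circ$ is a finite disjoint union of orbits $C_w$. Applied to the closure of $C_{w,F}$, it shows that the closure of $C_w$ consists of $C_w$ and orbits $C_{w'}$ with $\dim C_{w',F}<\dim C_{w,F}$. Hence
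\[
X_j=\bM\setminus\bigcup_{\dim C_{w,F}<j}C_w
\]
is a chain as in \eqref{eq:chain}, with $X^\circ=\bM^\circ$. Now (1) follows from Theorem \ref{thm:scheme}, and (3) follows from Theorem \ref{thm:stack} with $c=1$.

For (2) we need to know that the centers along $C_w$ do not depend on which point $x_w$ of the orbit is used. Two such points differ by an element of the Weyl group of $\cP_\xi$. A representative of this element lies in $\ucG(O[u])$, so the corresponding symmetry acts through a section of $H$. It carries the centers attached to the first point to those attached to the second, and it also preserves them. So the two sets of centers agree. Every symmetry as in (2) therefore preserves the centers at each stage, and Theorem \ref{thm:scheme}(2) applies.
\end{proof}

\section{Local models and Shimura varieties}

In this section we specialize $t$ to obtain resolutions of local models. We treat tame groups first, then Weil restrictions, and finally Shimura varieties.

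\subsection{Local models of tame groups}
Let $(G,\mu,\xi)$ be as in the introduction, with $G$ essentially tame. Moving $\xi$ slightly without changing $\cG_\xi$, we may assume that it is rational. We recall the construction of $\Mloc$ from \cite{PZ,Le}.

After a finite unramified extension $F'/F$, the group $G$ is a product of groups $\Res_{K/F'}G'$. Here $K/F'$ is totally ramified, and $G'$ is the specialization at a uniformizer $u=\pi$ of $K$ of a group $\uG$ as in Section \ref{subsec:global}, with $O=O_{F'}$. Let $Q(u)$ be the Eisenstein polynomial of $\pi$. Let $\Gr^Q$ classify $\ucG$-torsors on the $u$-line that are trivialized away from $Q=0$. Then $\Mloc$ is the normalization of the closure of $X_\mu$ in the product of the ind-schemes $\Gr^Q$, descended to $O_E$. For tame $G$ one can take a single factor and $Q=u-\varpi$.

The result is independent of these choices, and the local model of a reductive group is the base change of that of its adjoint group; see \cite{HPR,AGLR} and \cite[\S3]{KPZ}. A normal flat model of $X_\mu$ that maps to the closure also maps to $\Mloc$.

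\begin{lemma}\label{lem:action}
Let $Z$ be a regular flat projective model of $X_\mu$ over $O_L$, where $L\supset E$.
\begin{enumerate}
\item Suppose $L\supset F'$. For each factor, assume that the following actions on $X_\mu$ extend to $Z$: that of the jets of $\ucG$ along $Q=0$, and that of the elements of $\mathcal N(O[u^{\pm1}])$ fixing $\xi$. Then $\cG_\xi$ acts on $Z$.
\item If $\cG_\xi$ acts on $Z$, then $Z$ has a $\cG_\xi$-equivariant ample line bundle.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Reduction modulo $Q$ is a smooth surjection from the jet group onto the corresponding factor of $\cG_\xi^\circ$. Its kernel acts trivially on $X_\mu$, since $\mu$ is minuscule. By flatness it acts trivially on $Z$. The given elements of $\mathcal N$ specialize to representatives of all components of $\cG_\xi$. So the action of $G$ on $X_\mu$ extends over an open cover of $\cG_\xi$ by cosets of $\cG_\xi^\circ$.

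(2) Choose an ample bundle $\mathcal L$ on $Z$. After passing to a power, its generic fiber is $G$-linearized. The linearization is a rational section of a line bundle on $\cG_\xi^\circ\times Z$, whose divisor lies in the special fiber. This divisor is pulled back from $Z$, because $\cG_\xi^\circ$ has geometrically integral fibers. It vanishes on the unit section, so it is zero. Thus $\mathcal L$ is $\cG_\xi^\circ$-equivariant. Over an unramified extension, take the tensor product of its translates under the finite component group. This extension of the generic fiber is ample, is $\cG_\xi$-equivariant, and descends to $O_L$.
\end{proof}

\begin{theorem}\label{thm:tame}
Let $G$ be tame.
\begin{enumerate}
\item There is a $\cG_\xi$-equivariant projective morphism $\widetilde M\to\Mloc$, an isomorphism on generic fibers, such that $\widetilde M$ is regular and log smooth over $O_E$ and its reduced special fiber has simple normal crossings.
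\item Suppose $G$ is split and $N\xi\in X_*(S)$. Over $O_F[\varpi^{1/N}]$ there is a strictly semistable tame stack with a proper $\cG_\xi^\circ$-equivariant morphism to the base change of $\Mloc$, which is an isomorphism on generic fibers.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Take $O=O_{F'}$ and $m=e'$. The field $E'=EF'$ has ring of integers $O[t]/(t^m-\varpi)$. Let $\widetilde M'$ be the subscheme $t^m=\varpi$ of $\widetilde\bM$. The map $\Spec O_{E'}\to B$ is strict for the log structures, so $\widetilde M'$ is log smooth over $O_{E'}$.

At a point of characteristic $p$ on $\widetilde M'$, the local ring of $\widetilde\bM$ has a regular system of parameters that includes $\varpi$ and the equations $y_i$ of the divisors $\widetilde D_i$ through the point. The function $t$ is a unit times a nontrivial monomial in the $y_i$. We may therefore replace the parameter $\varpi$ by $t^m-\varpi$. Hence $\widetilde M'$ is regular and flat, and its reduced special fiber has simple normal crossings. Its generic fiber is $X_\mu$, so it maps to $\Mloc$. By Theorem \ref{thm:global}(2) and Lemma \ref{lem:action}, it is equivariant.

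It remains to descend to $O_E$. In \cite[\S\S3--4]{PZ}, the group $\ucG$ and its torus $S$ are defined over $O_F[u]$, and $\xi$ is fixed by the Galois group. So $\operatorname{Gal}(E'/E)$ acts by symmetries. It also acts on $B$, multiplying $t$ by the same roots of unity as $\varpi^{1/m}$, and it preserves $\bM^\circ$ by the definition of $E$. Theorem \ref{thm:global}(2) gives a descent datum on $\widetilde M'$ and on each of its divisors. This datum is effective by projectivity, and $E'/E$ is unramified. This proves (1).

(2) Take $m=N$, and restrict the stack $\mathcal M$ of Theorem \ref{thm:global}(3) to $t^N=\varpi$. The local calculation above applies on a smooth cover, and now $t$ vanishes to order one along each divisor.
\end{proof}

For Iwahori level and $G$ split and simple, one can take $\xi=\rho^\vee/h$ and $N=h$ in (2).

\subsection{Main theorem}
We use fine and saturated log schemes and their log blow-ups, as in \cite{Ka1,Ka2}. We also use the theorem of Knudsen, Mumford and Waterman \cite[Chapter III]{KKMS}: every rational polytope has a positive integer multiple which is a lattice polytope with a regular unimodular triangulation.

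\begin{theorem}\label{thm:main}
Let $G$ be essentially tame. There are a finite extension $L/E$, a strictly semistable projective $O_L$-scheme $\Mss$ with an action of $\cG_\xi$, and an equivariant morphism $\Mss\to\Mloc\otimes_{O_E}O_L$ which is an isomorphism on generic fibers.
\end{theorem}

\begin{proof}
We first construct a log smooth model, and then subdivide it.

Consider one factor $\Res_{K/F'}G'$. Choose a finite extension $L_0$ of $EF'$ that contains the roots $\pi_1,\dots,\pi_d$ of $Q$ and an $e$-th root $t_j$ of each $\pi_j$. Over $L_0$, this factor of $X_\mu$ is $\prod_j\mathsf G/P_{\mu_j}$ for minuscule coweights $\mu_j$. Let $\widetilde\bM_j$ be the scheme of Theorem \ref{thm:global} for $\mu_j$, with $m=e$. Let $M_j$ and $H_j$ be the base changes of $\widetilde\bM_j$ and $H$ along $t\mapsto t_j\in O_{L_0}$.

We define projective $O_{L_0}$-schemes $M^{(j)}$, each with a $\ucG$-torsor $\mathcal E_j$ on its $u$-line. Start with $M^{(0)}=\Spec O_{L_0}$ and the trivial torsor. The jets of $\mathcal E_{j-1}$ at $u=\pi_j$ form an $H_j$-torsor $\mathcal T_j$ over $M^{(j-1)}$. Put
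\[
M^{(j)}=\mathcal T_j\times^{H_j}M_j .
\]
This is projective over $M^{(j-1)}$, since $M_j$ has an equivariant ample line bundle. The map from $M_j$ to $\Gr_{\ucG}$ defines a modification $\mathcal E_j$ of $\mathcal E_{j-1}$ at $u=\pi_j$.

The last torsor $\mathcal E_d$ gives a morphism $M^{(d)}\to\Gr^Q$. The $\pi_j$ are distinct in $L_0$, so this morphism identifies the generic fiber with $\prod_j\mathsf G/P_{\mu_j}$. The jets of $\ucG$ along $Q=0$ act on $M^{(d)}$ by changing the trivialization of $\mathcal E_0$. The elements of $\mathcal N(O[u^{\pm1}])$ fixing $\xi$ act by Theorem \ref{thm:global}(2).

Do this for every factor, with a common field $L_0$, and let $M$ be the product. From now on $j$ runs over the roots for all factors. Subdivide the invariant divisors on $\widetilde\bM_j$ according to the multiplicity of $t$, so that
\[
\operatorname{div}(t)=\sum_{i=1}^{r_j}m_{ji}\widetilde D_{ji},\qquad m_{ji}>0 .
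\]
Each $\widetilde D_{ji}$ is still invariant. The associated line bundles with sections descend to $M$ and define a log structure on it. With this log structure, $M$ is \'etale locally isomorphic to $\prod_jM_j$.

For a finite extension $L/L_0$, let $M_L$ be the base change of $M$ to $O_L$ in the category of fine and saturated log schemes. It is finite over the ordinary base change, and it has the same generic fiber. By Theorem \ref{thm:global}(1), it is log smooth over $O_L$. Its characteristic monoids are dual to faces of the single cone
\[
\tau=\Bigl\{\bigl((n_{ji}),s\bigr):\ n_{ji},s\in\R_{\geq0},\ \ \sum_im_{ji}n_{ji}=s\cdot\val_L(t_j)\ \text{ for all }j\Bigr\},
\]
taken with its lattice of integer points. A uniformizer of $L$ corresponds to the coordinate $s$. The map from the dual monoid of $\tau$ to the characteristic sheaf of $M_L$ is globally defined and invariant, because each $\widetilde D_{ji}$ is invariant.

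The slice $s=1$ of $\tau$ is $\nu\Delta$, where $\nu$ is the ramification index of $L/L_0$ and $\Delta$ is a rational polytope independent of $L$. Choose $L$ so that $\nu\Delta$ has a regular unimodular triangulation. The corresponding projective subdivision of $\tau$ defines a log blow-up $\Mss\to M_L$ along an invariant ideal. It is an isomorphism on generic fibers, and the actions constructed above lift to it.

The scheme $\Mss$ is log smooth over $O_L$. Every cone of the subdivision is generated by part of a lattice basis, and $s=1$ on each generator. So the characteristic monoids of $\Mss$ are free, and a uniformizer maps to the sum of the generators. By \cite{Ka2}, $\Mss$ is regular and its special fiber is a reduced divisor with normal crossings. The crossings are simple, since the branches through a point are indexed by distinct rays of the subdivision. Being normal and flat, $\Mss$ maps to $\Mloc$. Finally, Lemma \ref{lem:action}(1) gives the action of $\cG_\xi$, and the map to $\Mloc$ is equivariant because it is so on generic fibers.
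\end{proof}

\subsection{Shimura varieties of abelian type}
Let $p>2$. Consider a Shimura variety $\mathrm{Sh}_{K_pK^p}$ of abelian type, where $K_p$ is parahoric and $K^p$ is sufficiently small. Let $E$ be the completion of its reflex field at a place over $p$. Let $G$ be its adjoint group over $\Q_p$, and let $\Mloc$ be the local model, base changed to $O_E$.

We use the following result of \cite[Theorem 1.1.1 and \S7]{KPZ}. There is an integral model $\mathscr S$ over $O_E$ with a diagram
\begin{equation}\label{eq:diagram}
\mathscr S\longleftarrow\widetilde{\mathscr S}\longrightarrow\Mloc .
\end{equation}
The left map is a torsor under a smooth model $\cG'$ of $G$ that maps to a stabilizer $\cG_\xi$. The right map is smooth and $\cG'$-equivariant.

\begin{theorem}\label{thm:shimura}
\begin{enumerate}
\item For some finite extension $L/E$, there is a strictly semistable $O_L$-scheme with a projective morphism to $\mathscr S\otimes_{O_E}O_L$ which is an isomorphism on generic fibers.
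\item If $G$ is tame, $\mathrm{Sh}_{K_pK^p}$ has a regular log smooth model over $O_E$ that is projective over $\mathscr S$.
\item Let $K_p'\subset K_p$ be an open normal subgroup of index prime to $p$, for example a pro-$p$ Iwahori subgroup in an Iwahori subgroup. Then $\mathrm{Sh}_{K_p'K^p}$ has a strictly semistable model over a finite extension of $E$ that is projective over $\mathscr S$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The group $\cG'$ acts on $\widetilde{\mathscr S}\times_{\Mloc}\Mss$. By Lemma \ref{lem:action}(2), this scheme has an equivariant line bundle that is ample relative to $\widetilde{\mathscr S}\otimes O_L$. It therefore descends along the torsor in \eqref{eq:diagram} to a projective $\mathscr S\otimes O_L$-scheme $\mathscr S^{\mathrm{ss}}$, with the same generic fiber. The fiber product is smooth over $\Mss$, and it is a torsor with connected generic fiber over $\mathscr S^{\mathrm{ss}}$. Hence $\mathscr S^{\mathrm{ss}}$ is regular and flat, with reduced special fiber having normal crossings. The smooth divisors on $\Mss$ indexed by the rays of the subdivision are invariant. They descend to $\mathscr S^{\mathrm{ss}}$, so the crossings are simple.

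(2) Apply the same descent to the scheme $\widetilde M$ of Theorem \ref{thm:tame}. The field $E$ may be larger than the reflex field of the adjoint datum, so we first take the saturated base change of $\widetilde M$ to $O_E$. This is log smooth, and its characteristic monoids are dual to faces of one cone, as in the proof of Theorem \ref{thm:main}. A projective subdivision of that cone into unimodular cones makes it regular and preserves equivariance.

(3) The map $\mathrm{Sh}_{K_p'K^p}\to\mathrm{Sh}_{K_pK^p}$ is a finite \'etale Galois cover of degree prime to $p$. By Abhyankar's lemma, the normalization of $\mathscr S^{\mathrm{ss}}$ in this cover is Kummer \'etale over $\mathscr S^{\mathrm{ss}}$. So it is log smooth over $O_L$, with trivial log structure on the generic fiber. Any such scheme of finite type becomes strictly semistable after a finite extension and a log blow-up, by \cite{KKMS} and \cite[Theorem 1.8]{Sa}.
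\end{proof}

The proof uses only the diagram \eqref{eq:diagram}. It therefore also applies when $p=2$, provided that $G$ is essentially tame and such a diagram is known. In particular, Siegel modular varieties of every genus with Iwahori level have regular log smooth models over $\Z_p$ for every $p$, and strictly semistable models over a finite extension.

\section*{Disclosure of AI use}
This paper, including its proofs, was written by an AI system.

\end{document}
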